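\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{defconst}[lemma]{Definition/Construction}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\grHom}{grHom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\grExt}{grExt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rad}{Rad}
\newcommand{\Db}{\mathcal{D}^b}
\newcommand{\Ol}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ds}[1]{\langle #1\rangle}
\newcommand{\Lt}{\otimes^{\mathbf{L}}}

\title{Symmetric algebras with cohomology of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
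\subjclass[2020]{16E05, 16E35, 16D50, 16P90}
\keywords{Complexity, intermediate growth, symmetric algebras, twisted
tensor products, Serre functors}

\begin{document}

\begin{abstract}
The cohomology of a commutative local ring grows polynomially or
exponentially. We show that this dichotomy fails for finite dimensional
symmetric algebras. Over any field of characteristic zero we construct
two such algebras whose $\Ext$-algebras grow like $n^{\sqrt n}$ and
$n^{\log n}$, up to constant factors in the exponents. Every module
over these algebras has a projective resolution of subexponential
growth, and yet some simple module has infinite complexity. We also
obtain algebras of finite global dimension whose Serre functors have
entropy zero and infinite polynomial entropy.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a finite dimensional algebra over a field $k$, and put
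\[ e_n(\Lambda)=\dim_k\Ext^n_\Lambda(\Lambda/\Rad\Lambda,\Lambda/\Rad\Lambda). \]
These numbers bound, up to a constant factor, the terms in the minimal
projective resolution of any finitely generated module. They grow at
most exponentially. If $\Lambda$ satisfies the finite generation
hypothesis \textbf{Fg}, then they grow polynomially, and the complexity
of a module is the dimension of its support variety \cite{EHSST}.

What growth is possible without \textbf{Fg}? Bergh and Oppermann proved
that a quantum complete intersection has \textbf{Fg} exactly when its
parameters are roots of unity \cite[Theorem~5.5]{BO}, while its
$\Ext$-algebra grows polynomially for all parameters
\cite[Theorem~5.3]{BO}. In the other classical cases one finds a
dichotomy between polynomial and exponential growth. For commutative
local rings this is due to Gulliksen \cite{Gu} and Avramov (see
\cite[Section~8]{Av}). Its topological counterpart is the
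elliptic--hyperbolic dichotomy of F\'elix, Halperin and Thomas
\cite{FHT}. It holds for Koszul algebras, whose Poincar\'e series are
rational, and for monomial algebras \cite{Ho}. For individual modules
over commutative rings, the question was raised in
\cite[Section~4.3]{Av}.

The main result of this paper (Theorem~\ref{thm.main}) is that there is
no such dichotomy for selfinjective algebras. If $k$ has characteristic
zero, then there are symmetric $k$-algebras $\Lambda_1$ and
$\Lambda_3$, of dimension $560$ and with $14$ simple modules, such that
\[ \log e_n(\Lambda_1)\asymp\sqrt n\,\log n,\qquad
   \log e_n(\Lambda_3)\asymp(\log n)^2 . \]
Here $f\asymp g$ means that $f/g$ lies between two positive constants
for all large $n$. Thus even a quasi-polynomial bound on all
resolutions does not force finite complexity. We know of no earlier
selfinjective algebra whose cohomology has intermediate growth. Our
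construction says nothing about positive characteristic, local algebras
or Hopf algebras.

The algebra $\Lambda_r$ is the trivial extension of an algebra $A_r$ of
finite global dimension. The link between resolutions over a trivial
extension and powers of the Serre functor goes back to \cite{PR,Ha}. It
was used to prove periodicity in \cite{CDIM} and finite complexity in
\cite{Pf}. Most of our work goes into determining the growth of the
Serre functor of $A_r$ (Theorem~\ref{thm.serre}).

We start from a twisted tensor product having a family of modules
parametrized by the projective plane, on which the Serre functor acts
by a translation. The idea of moving modules along an infinite orbit
comes from the examples of Gasharov and Peeva \cite{GP} and of Liu and
Schulz \cite{LS}. We then glue on a Kronecker algebra along a line in
the plane, in the sense of \cite{Or}. This step is modelled on
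noncommutative blowing up \cite{VdB}. Under the inverse Serre functor,
a point of the line gives rise to another one after a delay, and the
successive delays get longer. This produces intermediate growth. To
bound \emph{all} resolutions we must also control the point at infinity
of the line, which is fixed by the translation. There the direct
estimate is exponential, and we need a cancellation result
(Proposition~\ref{prop.fixed}) in the spirit of the reflection functors
of \cite{BGP}.

\section{Notation}

Throughout, $k$ is a field and $D=\Hom_k(-,k)$. Algebras and modules
are finite dimensional, and modules are left modules. We write
$\Db(\Delta)$ for the bounded derived category of an algebra $\Delta$.
If $\Delta$ has finite global dimension, then this category has the
Serre functor $S_\Delta=D\Delta\Lt_\Delta-$, with inverse
$\RHom_\Delta(D\Delta,-)$.

\begin{definition}
The \emph{size} of $X\in\Db(\Delta)$ is $\|X\|=\sum_i\dim_kH^i(X)$.
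\end{definition}

Size is invariant under shifts and subadditive on triangles. The letter
$c$ denotes positive constants, which may change from one estimate to
the next. If $M$ is a module graded by $\ZZ^2$, then $M\ds\gamma$ is
the shift with $M\ds\gamma_\delta=M_{\delta-\gamma}$, and $\grHom$ and
$\grExt$ refer to degree preserving maps. For gradings by $\ZZ$ we
write $M\{m\}$ instead.

\section{Serre functors of twisted tensor products}

Throughout this section, $B$ and $\Gamma$ are algebras of finite global
dimension. The group $\ZZ^2$ acts on $B$ by automorphisms
$b\mapsto\gamma\cdot b$, and $\Gamma$ is $\ZZ^2$-graded. When the
action is diagonal, the following is the twisted tensor product of
\cite{BO}.

\begin{defconst}
Let $V$ be $B\otimes_k\Gamma$ with the multiplication
\[ (b\otimes x)(b'\otimes x')=b\,(|x|\cdot b')\otimes xx'. \]
For a $B$-module $F$ and a graded $\Gamma$-module $M$, let
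$F\boxtimes M$ be $F\otimes_kM$ with the $V$-action
\[ (b\otimes x)(f\otimes m)=\bigl((-|x|-|m|)\cdot b\bigr)f\otimes xm. \]
Let $F^\gamma$ be the space $F$ with $b$ acting as $\gamma\cdot b$.
Then $F^\gamma\boxtimes M\ds\gamma=F\boxtimes M$.
\end{defconst}

The first part of the next lemma is the analogue of
\cite[Theorem~3.7]{BO}.

\begin{lemma}\label{lem.kunneth}
The algebra $V$ has finite global dimension whenever $B$ and $\Gamma$
are given by acyclic quivers with relations and the action fixes the
vertices of $B$. In that case, for bounded complexes $F,F',M,M'$ there
are natural isomorphisms
\begin{align*}
\Ext^*_V(F\boxtimes M,F'\boxtimes M')&\cong
 \bigoplus_{\gamma\in\ZZ^2}\Ext^*_B(F,F'^\gamma)\otimes_k
 \grExt^*_\Gamma(M,M'\ds\gamma),\\
S_V(F\boxtimes M)&\cong S_BF\boxtimes S_\Gamma M .
\end{align*}
\end{lemma}

\begin{proof}
Under the stated assumptions the quiver of $V$ is acyclic. We have
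$B\boxtimes\Gamma\ds\delta\cong B\boxtimes\Gamma\cong V$ for all
$\delta$, so $\boxtimes$ takes a pair of projective resolutions to a
projective resolution. It therefore suffices to give natural
isomorphisms when $F$ and $M$ are projective modules.

Maps $F\to F'^\gamma$ and $M\to M'\ds\gamma$ induce a map
$F\boxtimes M\to F'\boxtimes M'$. This defines the first isomorphism:
for $F=B$ and $M=\Gamma\ds\delta$ both sides are $F'\otimes_kM'$.
Next, the pairing
$\langle\xi\otimes\chi,b\otimes x\rangle=\xi(b)\chi(x)$ identifies the
$V$-module $DB\boxtimes D\Gamma$ with $DV$. Under this identification,
the right actions of $B$ and $\Gamma$ on $DV$ are those induced by the
right actions on $DB$ and $D\Gamma$. Hence the Nakayama functors
commute with $\boxtimes$ on projective modules.
\end{proof}

\section{Serre functors of triangular matrix algebras}\label{sec.tri}

Throughout this section, $V$ and $K$ are algebras of finite global
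dimension, $Y$ is a $V$-$K$-bimodule, and
\[ A=\begin{pmatrix}V&Y\\0&K\end{pmatrix}. \]
Then $A$ has finite global dimension. We put $j=Y\Lt_K-$, denote its
right adjoint $\RHom_V(Y,-)$ by $j^R$, and write
\[ \Phi=S_A^{-1}[1],\qquad \Psi=S_V^{-1}[1]. \]

The two diagonal idempotents give functors $u\colon\Db(A)\to\Db(V)$ and
$w\colon\Db(A)\to\Db(K)$, and $\|X\|=\|uX\|+\|wX\|$. These functors
have fully faithful left adjoints $u_!,w_!$ and right adjoints
$u_*,w_*$. In terms of the pair $(uX,wX)$ they are
\[ u_!U=(U,0),\quad w_!W=(jW,W),\quad u_*U=(U,j^RU),\quad w_*W=(0,W). \]
The usual semiorthogonal decompositions give triangle functors $L$ and
$C$, and functorial triangles
\begin{equation}\label{eq.sod}
w_!wX\to X\to u_!LX\to,\qquad X\to u_*uX\to w_*CX\to .
\end{equation}
Applying $u$ to the first gives the \emph{structure map} $jwX\to uX$.
Applying $w$ to the second shows that $CX$ is the cone of the adjoint
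map $wX\to j^RuX$. Thus $Cu_!=j^R$, and $E=Cw_!$ sends $W$ to the cone
of the unit $W\to j^RjW$.

\begin{lemma}\label{lem.step}
For $X\in\Db(A)$ there is a triangle
\[ u_!S_V^{-1}uX\to w_!S_K^{-1}CX\to\Phi X\to u_!\Psi uX . \]
In particular $w\Phi\cong S_K^{-1}C$.
\end{lemma}

\begin{proof}
Serre duality turns the adjunctions into isomorphisms
$S_Au_!\cong u_*S_V$ and $S_Aw_!\cong w_*S_K$. Now apply $S_A^{-1}$ to
the second triangle in \eqref{eq.sod}, and rotate.
\end{proof}

The powers of $\Phi$ are governed by the following endofunctors of
$\Db(K)$.

\begin{definition}
The \emph{return functors} are $\kappa_0=S_K^{-1}E$ and
$\kappa_m=S_K^{-1}j^R\Psi^mj$ for $m\ge1$.
\end{definition}

\begin{lemma}\label{lem.unfold}
Let $n\ge1$.
\begin{enumerate}
\item The object $\Phi^nu_!U$ is an iterated extension of $u_!\Psi^nU$
and the objects $\Phi^{n-1-m}w_!S_K^{-1}j^R\Psi^mU$ for $0\le m<n$,
each used once.
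\item The object $\Phi^nw_!W$ is an iterated extension of $u_!\Psi^njW$
and the objects $\Phi^{n-1-m}w_!\kappa_mW$ for $0\le m<n$, each used
once.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem.step} gives triangles
\[ w_!S_K^{-1}j^RU\to\Phi u_!U\to u_!\Psi U\to,\qquad
   w_!\kappa_0W\to\Phi w_!W\to u_!\Psi jW\to . \]
Apply $\Phi^{n-1}$. The first triangle gives (1) by induction, and the
second then gives (2).
\end{proof}

If $\kappa_mW$ is a nonzero sum of shifts of $W$ for every $m$, then
Lemma~\ref{lem.unfold} only bounds $\|\Phi^nw_!W\|$ exponentially. We
end this section with a situation in which nearly all of these terms
cancel. Suppose that $V$ and $Y$ are $\ZZ$-graded, with $K$ in degree
zero. Everything above then holds for graded modules as well, and
forgetting the grading does not change sizes.

\begin{proposition}\label{prop.fixed}
Let $O$ be a $K$-module in degree zero such that $\Ext^i_K(O,O)$ is $k$
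for $i=0,1$ and zero otherwise. Put $P=jO$, and suppose that
\begin{gather*}
S_K^{-1}O\cong O[-1],\qquad S_V^{-1}P\cong P\{-1\}[-4],\\
EO\cong O[-1]\oplus O\{-1\}[-2]\oplus O\{-1\}[-3].
\end{gather*}
Then $\|\Phi^nw_!O\|=(2n+1)\|O\|+(n+1)\|P\|$ for all $n\ge0$.
\end{proposition}

\begin{proof}
We work with graded modules. Call $O\{-m\}[-d]$ a \emph{copy} of $O$ of
\emph{level} $d-m$, and similarly for $P$. A map from a copy of $O$ of
level $l$ to one of level $l'$ vanishes unless $l-l'\in\{0,1\}$, and
when $l=l'$ it is zero or invertible. Since
$\Hom(O,EO)=\Hom(O,EO[-1])=0$, we have $\End(P)=k$. The functor
$S_K^{-1}$ raises levels by $1$, and $S_V^{-1}$ raises them by $3$. The
functor $E$ turns a copy of level $l$ into copies of levels $l+1$,
$l+1$ and $l+2$.

The object $X_n=\Phi^nw_!O$ is indecomposable. We prove by induction
that $wX_n=W^0\oplus W^1$, where
\begin{itemize}
\item $W^0$ is a sum of $n+1$ copies of $O$ of level $2n$,
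\item $W^1$ is a sum of $n$ copies of $O$ of level $2n+1$,
\item the structure map restricts to an isomorphism $jW^0\to uX_n$.
\end{itemize}
This is clear for $n=0$, and it implies the proposition.

Assume it for $n$. By the octahedral axiom, $CX_n$ is the cone of a map
$f\colon W^1\to EW^0$. The target has $2n+2$ summands of level $2n+1$
and $n+1$ summands of level $2n+2$. By the rule on levels, $f$ is a
matrix of scalars into the former summands.

Suppose that $f$ is not a split monomorphism. Then it vanishes on an
indecomposable summand $O'$ of $W^1$, so $O'\to j^RuX_n$ factors
through $W^0$. Correcting the inclusion of $O'$ by this factorization,
we get a split monomorphism $O'\to wX_n$ whose composite with
$wX_n\to j^RuX_n$ is zero. It lifts to $CX_n[-1]$, and the composite
\[ w_*O'\to w_*CX_n[-1]\to X_n\to w_*wX_n \]
is a split monomorphism. So $w_*O'$ is a summand of $X_n$. This is
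impossible, because $X_n$ is indecomposable and $uX_n\ne0$.

Hence $f$ is a split monomorphism, and $wX_{n+1}=S_K^{-1}CX_n$ consists
of $n+2$ copies of level $2n+2$ and $n+1$ copies of level $2n+3$.

It remains to study the structure map. We have $S_V^{-1}uX_n\cong jW'$,
where $W'$ is a sum of $n+1$ copies of $O$ of level $2n+3$. By Serre
duality and the rule on levels,
\[ D\Hom(S_A^{-1}X_n,w_!W')\cong\Hom(w_!W',X_n)\cong\Hom(W',wX_n)=0. \]
Therefore the counit $u_!S_V^{-1}uX_n\cong u_!jW'\to w_!W'$ factors
through the map $u_!S_V^{-1}uX_n\to w_!wX_{n+1}$ of
Lemma~\ref{lem.step}. Applying $u$, we see that the triangle
\[ S_V^{-1}uX_n\to jwX_{n+1}\to uX_{n+1}\to \]
splits. By the Krull--Schmidt theorem, $uX_{n+1}$ is a sum of $n+2$
copies of $P$ of level $2n+2$. The structure map of $X_{n+1}$ is a
split epimorphism, and its restriction to the summands of level $2n+3$
is a radical map. Its restriction to the summands of level $2n+2$ is
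thus an isomorphism.
\end{proof}

\section{Serre functors of intermediate growth}

From now on $k$ has characteristic zero and $r\in\{1,3\}$. We put
\[ \varphi(b)=rb+1,\qquad \ell_1(n)=\sqrt n,\qquad \ell_3(n)=\log n . \]
Let $(a,b)$ be affine coordinates on $\PP^2$, and consider the
commuting affine maps
\[ \sigma(a,b)=(a+1,b),\qquad g_1(a,b)=(a-b,\varphi(b)),\qquad
   g_2=\sigma g_1^{-1}, \]
as elements of $\operatorname{GL}_3(k)$. Note that
$g_2(a,\varphi(b))=(a+b+1,b)$. Let $i\colon Z\to\PP^2$ be the
projective line $a=0$. We label its points by $b\in k\cup\{\infty\}$,
and write $O_b$ for the skyscraper sheaf on $Z$ at $b$.

\begin{defconst}
Let $T=\Ol\oplus\Ol(1)\oplus\Ol(2)$ on $\PP^2$, and let
$T_Z=\Ol_Z(1)\oplus\Ol_Z(2)$. Put $B=\End(T)^{\rm op}$ and
$K=\End(T_Z)^{\rm op}$. By \cite{Be}, we may identify $\Db(B)$ and
$\Db(K)$ with the derived categories of coherent sheaves on $\PP^2$
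and on $Z$. Since $T$ is $\operatorname{GL}_3$-equivariant, there is an
action of $\ZZ^2$ on $B$, fixing the vertices, for which
\[ F^\gamma\cong(g_1^{\gamma_1}g_2^{\gamma_2})_*F . \]

Let $H$ be the Kronecker algebra, with one arrow in degree $0$ and one
in degree $1$. Let $R$ be the $H$-module of dimension vector $(1,1)$,
placed in degree $0$, on which these arrows act as $1$ and $0$,
respectively. Put $\Gamma=H\otimes_kH$ and $N=R\otimes_kR$, both graded
by $\ZZ^2$.

Let $V$ be the twisted tensor product of $B$ and $\Gamma$, and define
\[ Y=\Hom(T,i_*T_Z)\boxtimes N,\qquad
   A_r=\begin{pmatrix}V&Y\\0&K\end{pmatrix}. \]
We grade $V$ by the first coordinate of the grading of $\Gamma$, and
place $Y$ and $K$ in degree zero.
\end{defconst}

The algebra $A_r$ has dimension $15\cdot16+9\cdot4+4=280$, and it has
$3\cdot4+2=14$ simple modules. We use the notation of
Section~\ref{sec.tri} for $A=A_r$. The following graph records where
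the return functors send the integer points of $Z$.

\begin{definition}
The \emph{return graph} has vertex set $\ZZ$. For every $m\ge0$ it has
two arrows of \emph{delay} $m$, namely
\[ m\to\varphi(m)\qquad\text{and}\qquad\varphi(-m-1)\to-m-1 . \]
The \emph{duration} of a path with delays $m_1,\dots,m_s$ is
$\sum_t(m_t+1)$.
\end{definition}

\begin{lemma}\label{lem.return}
Let $m\ge0$.
\begin{enumerate}
\item For $b\in\ZZ$, the object $\kappa_mO_b$ is a direct sum of two
shifts of $O_{b'}$ for each arrow $b\to b'$ of delay $m$, together with
$O_b[-2]$ if $m=0$. The size of $\Psi^mjO_b$ does not depend on $m$ or
$b$.
\item The object $\kappa_m\Ol_Z(d)$ is a direct sum of at most four
shifts of sheaves $O_b$ with $b\in\ZZ\cup\{\infty\}$, together with
$\Ol_Z(d+3)[-2]$ if $m=0$. Moreover
$\|\Psi^mj\Ol_Z(d)\|\le c(|d|+m+1)$.
\item The module $O_\infty$ satisfies the hypotheses of
Proposition~\ref{prop.fixed}.
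\end{enumerate}
\end{lemma}

\begin{proof}
Write $\iota=-\boxtimes N$, and let $\iota^R$ be its right adjoint.
Since $\Ext^{>0}(T,i_*T_Z)=0$, we have $j=\iota i_*$ and
$j^R=i^!\iota^R$, where $i^!F=\mathbf{L}i^*F(1)[-1]$.

The only nonzero graded self-extension groups of $R$ are
$\grHom(R,R)=k$ and $\grExt^1(R,R\ds1)=k$, and $S_HR=R\ds1[1]$. As
$\ZZ$-graded modules,
$F^\gamma\boxtimes M\ds\gamma=(F\boxtimes M)\{\gamma_1\}$.
Lemma~\ref{lem.kunneth} therefore gives
\begin{align}
\iota^R\iota F&\cong F\oplus g_{1*}F\{-1\}[-1]\oplus g_{2*}F[-1]
   \oplus\sigma_*F\{-1\}[-2],\label{eq.monad}\\
S_V^{-1}\iota F&\cong\iota\bigl(\sigma_*F(3)\bigr)\{-1\}[-4].
   \label{eq.serre}
\end{align}
The unit $F\to\iota^R\iota F$ is the inclusion of the first summand.
For a sheaf $W$ on $Z$, the cone of the unit $W\to i^!i_*W$ is
$W(1)[-1]$, and $S_K^{-1}W=W(2)[-1]$.

It follows that, up to shifts and twists by line bundles, $\kappa_mW$
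is the direct sum of the objects
\[ i^!(h\sigma^m)_*i_*W,\qquad h\in\{1,g_1,g_2,\sigma\}, \]
except that for $m=0$ the summand with $h=1$ is replaced by
$W(3)[-2]$. In all other cases the line $h\sigma^mZ$ differs from $Z$,
because $k$ has characteristic zero. It meets $Z$ transversally in one
point, and this point is given as follows.
\begin{itemize}
\item If $h\in\{1,\sigma\}$, then $h\sigma^m$ fixes $\infty$.
\item If $h=g_1$, then $h\sigma^m$ sends the point $m$ of $Z$ to
$\varphi(m)$.
\item If $h=g_2$, then $h\sigma^m$ sends the point $\varphi(-m-1)$ of
$Z$ to $-m-1$.
\end{itemize}
The functor $i^!$ takes a line bundle on a transversal line to a
shifted skyscraper sheaf. It takes $i_*O_b$ to $O_b\oplus O_b[-1]$, and
it kills skyscraper sheaves at points outside $Z$. This describes
$\kappa_m$ in (1) and (2), and the claims about sizes follow from
\eqref{eq.serre}.

Finally, $\sigma$ fixes $\infty$, whereas $g_1$ and $g_2$ move it off
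$Z$. So \eqref{eq.monad} and \eqref{eq.serre} give (3).
\end{proof}

The next lemma shows that long paths in the return graph take a long
time.

\begin{lemma}\label{lem.paths}
For $n\ge2$, a path of duration at most $n$ has length at most
$c\,\ell_r(n)$.
\end{lemma}

\begin{proof}
An arrow of the first kind goes from a nonnegative vertex to a positive
one. An arrow of the second kind goes from a nonpositive vertex to a
negative one. So all arrows of a path are of the same kind. Consecutive
delays $m,m'$ then satisfy $m'=\varphi(m)$, except for arrows of the
second kind when $r=3$, where $m=\varphi(m')$. A path of length $s$
therefore has duration at least $\sum_{t=0}^{s-1}(\varphi^t(0)+1)$.
Now $\varphi^t(0)$ equals $t$ for $r=1$, and $(3^t-1)/2$ for $r=3$.
\end{proof}

We can now bound the growth of $\Phi$ on the whole derived category.

\begin{proposition}\label{prop.upper}
For $n\ge2$ we have $\log\|\Phi^nA_r\|\le c\,\ell_r(n)\log n$.
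\end{proposition}

\begin{proof}
We first treat points. For $b\in\ZZ$ put $f_b(t)=\|\Phi^tw_!O_b\|$. By
Lemmas~\ref{lem.unfold}(2) and \ref{lem.return}(1), there is a constant
$c_0$ with $f_b(0)\le c_0$ and
\[ f_b(t)\le c_0+f_b(t-1)+2\sum f_{b'}(t-1-m)\qquad(t\ge1). \]
The sum runs over the arrows $b\to b'$ of delay $m<t$, and there are at
most two of these. Let $s_b(t)$ be the maximal length of a path from
$b$ of duration at most $t$. We claim that
\[ f_b(t)\le c_0(5n+5)^{s_b(t)+1}\qquad\text{for }t\le n. \]
Indeed, add up the inequalities for the times $1,\dots,t$. Every term
$f_{b'}(t')$ coming from the sums has $s_{b'}(t')<s_b(t)$. So induction
gives $f_b(t)\le(n+1)\bigl(c_0+4c_0(5n+5)^{s_b(t)}\bigr)$, which proves
the claim.

Let $p(n)$ be the supremum of $\|\Phi^tw_!O_b\|$ over $t\le n$ and
$b\in\ZZ\cup\{\infty\}$. The claim and Lemma~\ref{lem.paths} bound the
terms with $b\in\ZZ$. Proposition~\ref{prop.fixed} and
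Lemma~\ref{lem.return}(3) bound those with $b=\infty$. Hence
$\log p(n)\le c\,\ell_r(n)\log n$.

Next we treat line bundles on $Z$. By Lemmas~\ref{lem.unfold}(2) and
\ref{lem.return}(2), for $1\le t\le n$ we have
\[ \|\Phi^tw_!\Ol_Z(d)\|\le c(|d|+t+1)+4t\,p(n)
   +\|\Phi^{t-1}w_!\Ol_Z(d+3)\|. \]
Consequently
\begin{equation}\label{eq.lines}
\|\Phi^tw_!\Ol_Z(d)\|\le c(|d|+n+1)^2p(n)\qquad\text{for }t\le n.
\end{equation}

Finally, $A_r=u_!V\oplus w_!K$, and \eqref{eq.lines} applies to $w_!K$.
By Lemma~\ref{lem.kunneth},
\[ \Psi^mV\cong T(3m)\boxtimes S_\Gamma^{-m}\Gamma\,[-m]. \]
The preprojective Kronecker modules grow linearly, so
$\|S_\Gamma^{-m}\Gamma\|\le c(m+1)^2$. Thus $\|\Psi^mV\|$ is bounded by
a polynomial in $m$. By the same lemma, $j^R\Psi^mV$ is a direct sum of
at most $c(m+1)^2$ shifts of line bundles $\Ol_Z(d)$ with
$|d|\le c(m+1)$. Lemma~\ref{lem.unfold}(1) and \eqref{eq.lines} now
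bound $\|\Phi^nu_!V\|$ by $p(n)$ times a polynomial in $n$.
\end{proof}

For the lower bound we show that nothing cancels along the path which
starts at $1$. Put $b_s=\varphi^s(1)$ and
$d_s=\sum_{t=0}^{s-1}(b_t+1)$. A complex on $Z$ with finite support is
the direct sum of its components at the points, and we write $W_b$ for
the component of $W$ at $b$.

\begin{proposition}\label{prop.lower}
Let $X_n=\Phi^nw_!O_1$ and $W_{n,s}=(wX_n)_{b_s}$. For $n\ge d_s$, the
object $W_{n,s}$ is a direct sum of exactly
\[ 2^s\binom{n-d_s+s}{s} \]
shifts of $O_{b_s}$. Moreover, $W_{n,s}[-2]$ is a direct summand of
$W_{n+1,s}$.
\end{proposition}

\begin{proof}
Let $\mathcal W$ be the triangulated category generated by the $O_b$
with $b$ a positive integer. Let $\mathcal U$ be generated by the
$\Psi^ajO_b$ with $a,b$ positive integers, and let $\mathcal X$ be
generated by $w_!\mathcal W$ and $u_!\mathcal U$. The only arrow
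leaving a vertex $b\ge1$ is $b\to\varphi(b)$, of delay $b$. Hence
$\kappa_0O_b=O_b[-2]$, and $\Phi\mathcal X\subseteq\mathcal X$.
Applying $w\Phi$ to the first triangle in \eqref{eq.sod} gives a
triangle in $\mathcal W$,
\begin{equation}\label{eq.rec}
\kappa_0wX\to w\Phi X\to S_K^{-1}j^RLX\to,
\end{equation}
which is natural in $X\in\mathcal X$.

Fix $b\ge1$, and let $GX$ be the component at $\varphi(b)$ of the third
term. The triangle functor $G$ vanishes on $w_!\mathcal W$. It also
vanishes on $u_!\Psi^ajO_{b'}$ unless $a=b'=b$. For $W\in\mathcal W$
and $U\in\mathcal U$, Lemma~\ref{lem.unfold} therefore yields, in this
order,
\[ G\Phi^mw_!W=0\ \ (0\le m<b),\qquad
   G\Phi^bw_!W\cong\kappa_b(W_b),\qquad G\Phi^bu_!U=0 . \]

Let $n\ge b$ and $W=(wX_{n-b})_b$. The cone of the natural map
$w_!W\to X_{n-b}$ is an extension of $u_!LX_{n-b}$ and $w_!W'$, where
$W'$ is the sum of the other components of $wX_{n-b}$. So the induced
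map $\Phi^bw_!W\to X_n$ becomes invertible under $G$, and
$GX_n\cong\kappa_bW$.

Since $\kappa_mO_b=0$ for $0<m<b$, Lemma~\ref{lem.unfold}(2) also shows
that $w\Phi^bw_!W$ is supported at $b$. Thus, for $X=\Phi^bw_!W$, the
second map in \eqref{eq.rec} is invertible at $\varphi(b)$. By
naturality, for $X=X_n$ this map is a split epimorphism at
$\varphi(b)$. Taking $b=b_s$, we obtain
\[ W_{n+1,s+1}\cong\kappa_0W_{n,s+1}\oplus\kappa_{b_s}W_{n-b_s,s}. \]
If $n<b_s$, then $GX_n=0$, and the same holds without the last summand.
The third term of \eqref{eq.rec} has no component at $b_0=1$, so
$W_{n,0}=O_1[-2n]$.

By induction and Lemma~\ref{lem.return}(1), each $W_{n,s}$ is a direct
sum of shifts of $O_{b_s}$. Hence $\kappa_0W_{n,s}=W_{n,s}[-2]$, which
gives the last claim. The generating series $h_s(z)$ in $n$ for the
number of summands satisfy $h_0(z)=1/(1-z)$ and
$(1-z)h_{s+1}(z)=2z^{b_s+1}h_s(z)$. Therefore
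$h_s(z)=2^sz^{d_s}/(1-z)^{s+1}$.
\end{proof}

Combining the two bounds gives the main result of this section.

\begin{theorem}\label{thm.serre}
We have $\log\|S_{A_r}^{-n}A_r\|\asymp\ell_r(n)\log n$.
\end{theorem}

\begin{proof}
The upper bound is Proposition~\ref{prop.upper}. Let $s(n)$ be the
largest $s$ with $d_s\le n/2$. Then $s(n)\asymp\ell_r(n)$, and
$s(n)\le\sqrt n$ because $d_s\ge s^2/2$. For large $n$ and $s=s(n)$,
Proposition~\ref{prop.lower} gives
\begin{equation}\label{eq.low}
\|W_{n,s}\|\ge\Bigl(\frac n{2s}\Bigr)^s\ge\Bigl(\frac{\sqrt n}2\Bigr)^s
 \ge n^{c\,\ell_r(n)} .
\end{equation}
Since $w_!O_1$ is a perfect complex,
$\|W_{n,s}\|\le\|X_n\|\le c\|\Phi^nA_r\|$.
\end{proof}

Serre duality gives $\|S_{A_r}^{n+1}A_r\|=\|S_{A_r}^{-n}A_r\|$. The
entropy \cite{DHKK} and the polynomial entropy \cite{FFO} of
$S_{A_r}$, both at parameter $0$, are the exponential and the
polynomial growth rate of this sequence. So we obtain the following.

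\begin{corollary}
The Serre functor of $A_r$ has entropy zero and infinite polynomial
entropy.
\end{corollary}

\section{Symmetric algebras}

We now pass to the trivial extension $\Lambda_r=A_r\ltimes DA_r$, which
is a symmetric algebra. Modules over $A_r$ are regarded as
$\Lambda_r$-modules, and all simple $\Lambda_r$-modules arise in this
way. The following formula is well known (cf.\ \cite{PR,Ha}), and we
include the short proof.

\begin{lemma}\label{lem.triv}
Let $A$ have finite global dimension, let $\Lambda=A\ltimes DA$, and
let $M$ be an $A$-module. Then
\[ \Ext^d_\Lambda(A,M)\cong\bigoplus_{n=0}^dH^{d-n}(S_A^{-n}M). \]
\end{lemma}

\begin{proof}
Give $DA$ degree one, and consider the complex $Q=A\Lt_\Lambda A$ of
graded $A$-bimodules. Applying $A\Lt_\Lambda-$ to
$0\to DA\{1\}\to\Lambda\to A\to0$ gives a triangle
$(Q\Lt_ADA)\{1\}\to A\to Q\to$. So the homogeneous components satisfy
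$Q_0\cong A$ and $Q_n\cong Q_{n-1}\Lt_ADA[1]$ for $n\ge1$. Hence
\[ \RHom_\Lambda(A,M)\cong\RHom_A(Q,M)\cong\prod_{n\ge0}S_A^{-n}M[-n]. \]
Finally, $S_A^{-n}M$ has no cohomology in negative degrees.
\end{proof}

We are now able to prove the result stated in the introduction.

\begin{theorem}\label{thm.main}
Let $k$ be a field of characteristic zero. The symmetric algebras
$\Lambda_1$ and $\Lambda_3$ satisfy
\[ \log e_d(\Lambda_1)\asymp\sqrt d\,\log d,\qquad
   \log e_d(\Lambda_3)\asymp(\log d)^2 . \]
\end{theorem}

\begin{proof}
Write $A=A_r$, $\Lambda=\Lambda_r$ and $e_d=e_d(\Lambda)$, and let $g$
be the global dimension of $A$. The module
$\bar A=A/\Rad A=\Lambda/\Rad\Lambda$ has a resolution of length $g$ by
projective $A$-modules. Together with Lemma~\ref{lem.triv}, this gives
\[ e_d\le c\sum_{t=0}^g\dim_k\Ext^{d-t}_\Lambda(A,\bar A)
   \le c\sum_{n=0}^d\|S_A^{-n}\bar A\|
   \le c\sum_{n=0}^d\|S_A^{-n}A\|. \]
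The upper bounds follow from Theorem~\ref{thm.serre}.

For the lower bounds, note that $M=w_!O_1$ is a module, because $O_1$
and $jO_1$ are. Induction on length gives
$\dim_k\Ext^d_\Lambda(A,M)\le c\,e_d$. By Lemma~\ref{lem.triv}, the
space $H^{d-2n}(W_{n,s})$ is a direct summand of $\Ext^d_\Lambda(A,M)$.

Let $n$ be large and $s=s(n)$. The cohomology of $S_A^{-n}M$ lies in
the degrees $0,\dots,gn$. So there is a $d_0\le(g+1)n$ with
\[ \dim_kH^{d_0-2n}(W_{n,s})\ge\frac{\|W_{n,s}\|}{gn+1}. \]
For every $t\ge0$, the object $W_{n,s}[-2t]$ is a summand of
$W_{n+t,s}$. Hence the same number is a lower bound for
$\dim_k\Ext_\Lambda^{d_0+4t}(A,M)$. As over any finite dimensional
algebra, $e_{d+1}\le c\,e_d$ for all $d$. Therefore
\[ e_d\ge\frac{c\,\|W_{n,s}\|}{gn+1}\qquad\text{for all }d\ge(g+1)n. \]
Now take $n=\lfloor d/(g+1)\rfloor$ and apply \eqref{eq.low}.
\end{proof}

We end with some consequences for the module categories of these
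algebras.

\begin{corollary}
Let $r\in\{1,3\}$.
\begin{enumerate}
\item The minimal projective resolution of every $\Lambda_r$-module
grows subexponentially, but some simple module has infinite complexity.
\item The series $\sum_de_d(\Lambda_r)z^d$ has the unit circle as its
natural boundary.
\end{enumerate}
\end{corollary}

\begin{proof}
The $d$th term of the minimal resolution of a module $M$ has dimension
at most $c\,e_d(\Lambda_r)\dim_kM$. For $M=\Lambda_r/\Rad\Lambda_r$ it
has dimension at least $e_d(\Lambda_r)$. So (1) follows from
Theorem~\ref{thm.main}.

The series in (2) has integer coefficients and radius of convergence
one. It is not rational, since its coefficients are not polynomially
bounded. By the P\'olya--Carlson theorem, such a series has the unit
circle as its natural boundary.
\end{proof}

\end{document}
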